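\documentclass[a4paper,leqno]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{rmrk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calZ}{\mathcal{Z}}
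\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fnb}{\overline{\mathfrak{n}}}
\newcommand{\half}{\tfrac12}

\DeclareMathOperator{\upO}{O}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\const}{const}

\numberwithin{equation}{section}

\title{Resonances and the Selberg zeta function for pseudo-Riemannian hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a pseudo-Riemannian hyperbolic space over $\R$, $\C$ or $\H$, of any dimension and signature, and let $\Gamma$ be an Anosov group of isometries with domain of discontinuity $\Omega\subseteq X$. This includes the convex cocompact groups of Danciger--Gu\'eritaud--Kassel. We show that the resolvent of the Laplace--Beltrami operator on $\Gamma\backslash\Omega$, defined by summing the resolvent of $X$ over $\Gamma$, continues meromorphically to $\C$. Outside the half-integers its poles are exactly the zeros of the Selberg zeta function, with the same multiplicities, and the images of the residue operators are the Poisson transforms of invariant distributions on the limit set. We deduce an exact trace formula, a sharp upper bound for the number of resonances, and the existence of infinitely many of them.

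For Riemannian hyperbolic manifolds these results go back to Mazzeo--Melrose, Guillop\'e--Zworski, Patterson--Perry and Bunke--Olbrich. In indefinite signature, Delarue--Guillarmou--Monclair obtained the continuation for quasi-Fuchsian anti-de Sitter $3$-manifolds and asked for a trace formula relating the poles to a zeta function.
\end{abstract}

{\noindent\small\textbf{Mathematics Subject Classification (2020)} --- Primary: 58J50, 11M36; Secondary: 22E40, 37C30, 43A85.}

\section*{Introduction}

On a convex cocompact hyperbolic manifold of dimension $2\rho+1$, the resolvent
$$ (\Delta-\rho^2+s^2)^{-1} \qquad (\RE s>\rho) $$
of the positive Laplacian continues meromorphically to $s\in\C$, by work of Mazzeo--Melrose~\cite{MM87} and Guillop\'e--Zworski~\cite{GZ95}. Its poles are the resonances of the manifold. Much of what is known about them rests on a theorem of Patterson--Perry~\cite{PP01} and Bunke--Olbrich~\cite{BO99}: apart from a set of half-integers, the resonances are the zeros of the Selberg zeta function. This turns a spectral problem into a problem about closed geodesics and leads to trace formulas (see Perry~\cite{Per03} and Guillarmou--Naud~\cite{GN06}).

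For indefinite metrics, Frahm--Spilioti~\cite{FS23} continued the resolvent of the pseudo-Riemannian hyperbolic spaces themselves and found its poles (see also Roby~\cite{Rob23}). Delarue--Guillarmou--Monclair~\cite{DGM25} then treated a family of quotients, the quasi-Fuchsian anti-de Sitter manifolds of dimension three. They defined a resolvent by summation over the group and continued it meromorphically. They left open whether its poles are related to the zeros of a Selberg zeta function by a trace formula, and whether every horocyclically invariant Ruelle resonant state gives a non-zero eigenfunction on the manifold.

In this paper we answer both questions outside the half-integers, and we do so in all dimensions and signatures. Let
$$ X=G/H=\U(p,q;\F)/\big(\U(1;\F)\times\U(p-1,q;\F)\big) \qquad (\F=\R,\C,\H) $$
with $p\geq2$ and $q\geq1$. Put $d=\dim_\R\F$ and $\rho=\frac{d(p+q)-2}{2}$, and write $-\Box$ for the Laplace--Beltrami operator. The boundary $B$ of $X$ is the manifold of isotropic lines in $\F^{p,q}$. Let $\Gamma\subseteq G$ be a torsion-free, non-cyclic subgroup which is Anosov with respect to $B$, and let $\Lambda\subseteq B$ be its limit set. Then $\Gamma$ acts properly on the open set $\Omega\subseteq X$ of points which are not orthogonal to any point of $\Lambda$. We assume $\Omega\neq\emptyset$ and put
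$$ X_\Gamma=\Gamma\backslash\Omega. $$
This covers the manifolds of \cite{DGM25} and the convex cocompact groups of Danciger--Gu\'eritaud--Kassel~\cite{DGK18}. In fact, every torsion-free, non-cyclic Anosov subgroup of a semisimple Lie group provides an example after a suitable linear embedding (see Remark~\ref{rem:Examples}).

Let $G_s(x,y)$ be the distribution kernel of the resolvent $R(s)=(\Box-\rho^2+s^2)^{-1}$ of $X$. Following \cite{DGM25}, we call the operator $R_\Gamma(s)$ with kernel
$$ \sum_{\gamma\in\Gamma}G_s(x,\gamma y) \qquad (x,y\in\Omega,\ \RE s\gg0) $$
the \emph{resolvent} of $X_\Gamma$. It inverts $\Box-\rho^2+s^2$ from both sides. The manifold $X_\Gamma$ is in general incomplete, and we do not claim that $R_\Gamma(s)$ comes from a self-adjoint extension of $\Box$.

\begin{thmalph}[see Theorem~\ref{thm:MeroCont}]\label{thm:A}
The resolvent $R_\Gamma(s):C_c^\infty(X_\Gamma)\to\calD'(X_\Gamma)$ continues meromorphically to $s\in\C$. Its poles outside $\half\Z$ have finite rank.
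\end{thmalph}

We call the poles outside $\half\Z$ \emph{resonances}, and we define the multiplicity $m(s)$ as the rank of the residue. For $\gamma\neq e$, let $e^{\ell(\gamma)}$ be the spectral radius of $\gamma$, and let $D_\gamma$ be the differential of $\gamma$ at its attracting fixed point in $B$. The \emph{Selberg zeta function} is the product
$$ Z_\Gamma(s)=\prod_{[\gamma]\text{ primitive}}\ \prod_{k=0}^\infty\det\big(1-e^{-(s+\rho)\ell(\gamma)}S^kD_\gamma\big) \qquad (\RE s\gg0) $$
over the primitive conjugacy classes, where $S^k$ is the $k$-th symmetric power. It continues meromorphically to $\C$. Our main result is the following.

\begin{thmalph}[see Theorem~\ref{thm:Main}]\label{thm:B}
For every $s\in\C\setminus\half\Z$ we have $m(s)=\ord_sZ_\Gamma$.
\end{thmalph}

The excluded set contains the poles of $R(s)$, many of which have infinite rank by \cite{FS23}. Already in the Riemannian case it also contains the topological singularities of $Z_\Gamma$. For the variant of the resolvent used in \cite{DGM25}, only $0,-\half,-1,\ldots$ have to be excluded (see Remark~\ref{rem:DGM}).

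To describe the residue operators, let $\Xi\to B$ be the isotropic cone and $P(x,b)$ the Poisson kernel. Let $\calI(s)$ be the space of $\Gamma$-invariant distributions on $\Xi$ which are supported over $\Lambda$ and are generalized eigenvectors of the Euler operator with eigenvalue $s-\rho$. Its homogeneous elements are invariant distribution vectors of a degenerate principal series of $G$.

\begin{thmalph}[see Theorem~\ref{thm:Main}]\label{thm:C}
For $s\notin\half\Z$, the Poisson transform is an isomorphism from $\calI(s)$ onto the image of the residue of $R_\Gamma$ at $s$. This image consists of real analytic generalized eigenfunctions of $\Box$. The eigenfunctions in it are the functions
$$ x\mapsto\int_BP(x,b)^{-s-\rho}u(b)\,db \qquad (u\in\calI(s)\text{ homogeneous}). $$
\end{thmalph}

Each conjugacy class $[\gamma]\neq[e]$ corresponds to a closed orbit of the spacelike geodesic flow. We write $\ell_0(\gamma)$ for its primitive period and $\calP_\gamma$ for its linearized Poincar\'e map.

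\begin{thmalph}[see Theorem~\ref{thm:Trace}]\label{thm:D}
The number of resonances with $|s|\leq r$ is $O(r^{\dim X})$. As distributions on $t>0$,
$$ \sum_{s\notin\frac12\Z}m(s)e^{st}+\Theta(t)=\sum_{[\gamma]\neq[e]}\frac{\ell_0(\gamma)}{|\det(1-\calP_\gamma)|^{1/2}}\,\delta(t-\ell(\gamma)), $$
where $\Theta(t)=\sum_{s\in\frac12\Z}(\ord_sZ_\Gamma)e^{st}$ is real analytic. In particular, there are infinitely many non-real resonances, and they determine the set of lengths $\ell(\gamma)$.
\end{thmalph}

The exponent $\dim X$ is attained (see Remark~\ref{rem:Fuchsian}).\\

The Riemannian proofs of Theorem~\ref{thm:B} use ellipticity and the scattering operator of the conformal boundary. Here $\Box$ is not elliptic, and $X_\Gamma$ need not have a conformal boundary. We work with the geodesic flow instead. For Theorem~\ref{thm:A} we follow the strategy of \cite{DGM25}, which builds on Dang--Rivi\`ere~\cite{DR24}, and apply the results of Dyatlov--Guillarmou~\cite{DG16} on the flow space of Delarue--Monclair--Sanders~\cite{DMS25a,DMS25b}. This writes the polar part of $R_\Gamma$ as a sum over shifted Ruelle resonances, and $\ord_sZ_\Gamma$ as an alternating sum over several vector bundles. The main problem is to control the cancellations in both sums. We collect the resonant states of all tensor bundles into one module for the Lie algebra of $G$ and decompose it by infinitesimal characters. In both sums only one character survives, in the first because of the differential equation and in the second by a theorem of Casselman--Osborne. A single vanishing statement (Proposition~\ref{prop:Vanishing}) then reduces both to $\calI(s)$. Two of the ideas used here come from compact Riemannian quotients. Differentiating resonant states along horospheres until they vanish is due to Dyatlov--Faure--Guillarmou~\cite{DFG15} (see \cite{GHW18} for convex cocompact surfaces), and the use of $\fn$-cohomology for the divisor of a zeta function is due to Juhl~\cite{Juh01}.

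Zeta functions and Poincar\'e series of Anosov groups have been continued by Pollicott--Sharp~\cite{PS24}, in \cite{DMS25a,DMS25b}, and by Guedes Bonthonneau--Lefeuvre--Weich~\cite{GLW26}, so we claim no novelty for the continuation of $Z_\Gamma$ itself. Complete standard quotients $\Gamma\backslash X$, for which $\Box$ is essentially self-adjoint, are studied by Kassel--Kobayashi~\cite{KK19} and Mehdi--Olbrich~\cite{MO26}.

We do not determine the multiplicities at the half-integers, where we expect correction terms involving the Euler characteristic of $\Gamma$. We also leave aside the octonionic plane.

\section{Pseudo-Riemannian hyperbolic manifolds}

We fix the notation for hyperbolic spaces, following \cite{Far79,FS23}, and introduce their quotients. Throughout, $\N=\{0,1,2,\ldots\}$, and all pairings and transposes are bilinear.

\subsection{Hyperbolic spaces and spacelike geodesics}

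Put $n=p+q$ and
$$ [x,y]=\overline{y_1}x_1+\cdots+\overline{y_p}x_p-\overline{y_{p+1}}x_{p+1}-\cdots-\overline{y_n}x_n \qquad (x,y\in\F^n). $$
Then $X=\{x:[x,x]=1\}/\U(1;\F)$, with the metric induced by $-\RE[\cdot,\cdot]$ and base point $x_0=(1,0,\ldots,0)$. Let $\xi_\pm=(1,0,\ldots,0,\pm1)$. Let $a_t=\exp(tE)\in G$ multiply $\xi_\pm$ by $e^{\pm t}$ and fix $V_0=\xi_+^\perp\cap\xi_-^\perp$. Put $A=\{a_t:t\in\R\}$ and
$$ M=\{\operatorname{diag}(a,m',a):a\in\U(1;\F),\ m'\in\U(p-1,q-1;\F)\}. $$
The Lie algebra of $G$ splits as $\fg=\fnb\oplus\fm\oplus\fa\oplus\fn$. The eigenvalues of $\ad E$ on $\fn$ lie in $\{1,2\}$ and have sum $2\rho$, and $\fnb\simeq\fn^*$ as $MA$-modules. With $N=\exp\fn$ we have
$$ \Xi=\{\xi\neq0:[\xi,\xi]=0\}/\U(1;\F)\simeq G/MN,\qquad B=\Xi/\R_+\simeq G/MAN. $$
Note that $\dim B=\dim X-1$. We realize $B\subseteq\Xi$ by vectors of Euclidean length one and write $db$ for its rotation invariant measure. The integral over $B$ is $G$-invariant on homogeneous functions of degree $-2\rho$. The Poisson kernel $P(x,\xi)=|[x,\xi]|$ satisfies $\Box P(\cdot,\xi)^{s-\rho}=(\rho^2-s^2)P(\cdot,\xi)^{s-\rho}$ where it does not vanish.

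The map $gM\mapsto(g\xi_+,g\xi_-)$ identifies $G/M$ with the pairs $(\xi,\eta)$ of isotropic vectors with $[\xi,\eta]=2$, modulo $\U(1;\F)$. Writing $\xi=x+\dot x$ and $\eta=x-\dot x$ identifies it with the bundle $\pi:G/M\to X$ of unit spacelike vectors. The geodesic flow is $\varphi_t(gM)=ga_tM$, and $\pi(\varphi_t(x,\dot x))=x\cosh t+\dot x\sinh t$. The flip $\iota(x,\dot x)=(x,-\dot x)$ is right translation by $\operatorname{diag}(1,\ldots,1,-1)\in H$.

On $\calO=\{(x,y)\in X\times X:|[x,y]|>1\}$ define $t(x,y)>0$ by $\cosh t=|[x,y]|$. The map $(v,t)\mapsto(\pi(v),\pi(\varphi_tv))$ is a diffeomorphism $G/M\times(0,\infty)\to\calO$. For a suitable invariant measure $dv$,
\begin{equation}\label{eq:Jacobian}
dx\,dy=J(t)\,dt\,dv,\qquad J(t)=(2\sinh t)^{d(n-1)-1}(2\cosh t)^{d-1}.
\end{equation}
On functions of $t$ the operator $-\Box$ acts as $\partial_t^2+\frac{J'}{J}\partial_t$. The solution of $\Box\Phi=(\rho^2-s^2)\Phi$ with leading term $e^{-(s+\rho)t}$ is the Jacobi function (see \cite{Koo84})
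$$ \Phi_s(t)=(2\cosh t)^{-s-\rho}\,{_2F_1}\big(\tfrac{s+\rho}{2},\tfrac{s+\rho+2-d}{2};s+1;\cosh^{-2}t\big). $$
It is meromorphic in $s$ with poles contained in $-1-\N$, and it has an expansion
\begin{equation}\label{eq:Expansion}
J(t)\Phi_s(t)=\sum_{k=0}^\infty b_k(s)e^{-(s-\rho+2k)t},\qquad b_0=1.
\end{equation}
After removing the factor $e^{-(s-\rho)t}$, this is a power series in $e^{-2t}$ which converges in the unit disc, locally uniformly in $s$ away from the poles.

\subsection{The resolvent of $X$}

By \cite[Theorems A and B]{FS23}, where the parameter is $\zeta=is$, the $L^2$-resolvent $R(s)$ continues from $\RE s>0$ to a meromorphic family $C_c^\infty(X)\to\calD'(X)$ on $\C$ with poles in $\half\Z$. We need its kernel on $\calO$.

\begin{lem}\label{lem:Kappa}
On $\calO$ we have $G_s(x,y)=\kappa(s)\Phi_s(t(x,y))$, where
$$ \kappa(s)=\const\times2^s\,\frac{\Gamma(\frac{s+\rho}{2})\Gamma(\frac{s+dq-\rho}{2})\Gamma(\frac{dp-\rho-s}{2})}{\Gamma(s+1)\Gamma(\frac{d-\rho-s}{2})} $$
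with a non-zero constant. In particular, the zeros and poles of $\kappa$ lie in $\half\Z$.
\end{lem}

The proof is given in Appendix~\ref{app:Kappa}.

\subsection{Anosov subgroups}

Let $\sigma_1(g)=\|g\|\geq\sigma_2(g)\geq\cdots$ be the singular values of $g\in G$ over $\F$. A finitely generated subgroup $\Gamma\subseteq G$ is \emph{Anosov} (with respect to $B$) if $\sigma_2(\gamma)/\sigma_1(\gamma)$ decays exponentially in the word length of $\gamma$. Then $\Gamma$ is discrete, and for some $c\in(0,1)$
\begin{equation}\label{eq:Gap}
\sigma_2(\gamma)=O(\|\gamma\|^{1-c}).
\end{equation}
By \cite{KLP18,BPS19}, $\Gamma$ is word hyperbolic, and its Gromov boundary is equivariantly homeomorphic to a compact set $\Lambda\subseteq B$ with the following properties:
\begin{itemize}
\item[(A1)] $[\zeta,\zeta']\neq0$ for distinct $\zeta,\zeta'\in\Lambda$.
\item[(A2)] If $\gamma_j^{\pm1}\to\zeta_\pm\in\Lambda$ in the Gromov compactification, then every accumulation point of $\gamma_j/\|\gamma_j\|$ has image $\zeta_+$ and kernel $\zeta_-^\perp$.
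\end{itemize}
From now on $\Gamma$ is Anosov, torsion-free and not cyclic, and we assume that
$$ \Omega=\{x\in X:[x,\zeta]\neq0\text{ for all }\zeta\in\Lambda\} $$
is not empty. Let $\delta_\Gamma<\infty$ be the abscissa of convergence of $\sum_\gamma\|\gamma\|^{-\lambda}$. For a compact set $C\subseteq\Omega$, property (A2) gives
\begin{equation}\label{eq:Distance}
|[x,\gamma y]|\asymp\|\gamma\| \qquad\text{for $x,y\in C$ and all but finitely many $\gamma$.}
\end{equation}
Hence $\Gamma$ acts properly and freely on $\Omega$, and $X_\Gamma=\Gamma\backslash\Omega$ is a manifold.

\begin{rmrk}\label{rem:Examples}
For the convex cocompact groups of \cite{DGK18}, $\Lambda$ lifts to a cone on which $[\zeta,\zeta']>0$ for non-proportional vectors. The sum of two such vectors then defines a point of $\Omega$. For an arbitrary Anosov subgroup of $\upO(p,q)$ one can pass to the symmetric square of $\R^{p,q}$, where $\zeta^2+\zeta'^2$ defines a point of $\Omega$. Finally, every Anosov representation into a semisimple group becomes Anosov in the above sense after composition with a suitable orthogonal representation (see \cite[Section 4]{GW12}).
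\end{rmrk}

\section{The geodesic flow}

We recall the flow space of $\Gamma$ and its resonant states, and we express the divisor of $Z_\Gamma$ through them.

\subsection{The flow space}

The results of this subsection are due to Delarue--Monclair--Sanders~\cite{DMS25a,DMS25b}. We include short proofs of the statements in the form we need. Let $\calU\subseteq G/M$ be the open set of pairs $(\xi,\eta)$ such that no point of $\Lambda$ is orthogonal to both $\xi$ and $\eta$. It is invariant under $\Gamma$, $\varphi_t$ and $\iota$. It contains $\pi^{-1}(\Omega)$, and by (A1) it contains the closed sets
$$ \widetilde\calK_+=\{(\xi,\eta):\xi\in\Lambda\},\qquad\widetilde\calK_-=\{(\xi,\eta):\eta\in\Lambda\},\qquad\widetilde\calK=\widetilde\calK_+\cap\widetilde\calK_-. $$
Here and below we write $\xi\in\Lambda$ if the line through $\xi$ belongs to $\Lambda$.

\begin{lem}\label{lem:Relations}
Let $C\subseteq G$ be compact with image in $\calU$, and consider the relations $ga_tm=\gamma g'$ with $g,g'\in C$, $m\in M$ and $\gamma\in\Gamma$.
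\begin{enumerate}[(1)]
\item We have $e^{|t|}\asymp\|\gamma\|$ and $\|m\|=O(e^{(1-c)|t|})$. For $t\geq0$, the norms of $\Ad(a_tm)^{-1}|_\fn$ and $\Ad(a_tm)|_{\fnb}$ are $O(e^{-ct})$.
\item Suppose that along a sequence of relations $g_j\to g$, $g_j'\to g'$, $\gamma_j\to\zeta_+\in\Lambda$ and $t_j\to\pm\infty$. Then $g\xi_\pm$ spans $\zeta_+$, and $g'\xi_\mp\in\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
By compactness it suffices to consider sequences with $g_j\to g$, $g_j'\to g'$ and $\gamma_j^{\pm1}\to\zeta_\pm$. Put $l_j=a_{t_j}m_j=g_j^{-1}\gamma_jg_j'$. We may assume $l_j/\|l_j\|\to l$. By (A2), $l$ has image $g^{-1}\zeta_+$ and kernel $(g'^{-1}\zeta_-)^\perp$. Since $l$ has rank one and preserves each summand of $\xi_+\F\oplus V_0\oplus\xi_-\F$, it is non-zero on exactly one of them. Since $g'M\in\calU$, it does not annihilate both $\xi_+$ and $\xi_-$.

Suppose $l\xi_+\neq0$; the other case is symmetric. Then $e^{t_j}\asymp\|\gamma_j\|$, the vector $g\xi_+$ spans $\zeta_+$, and $g'\xi_-$ spans $\zeta_-$. Moreover $\|m_j\|=o(\|l_j\|)$, so $\|m_j\|\leq\sigma_2(l_j)\asymp\sigma_2(\gamma_j)$ for large $j$. Now \eqref{eq:Gap} gives the bound for $\|m\|$. The last claim of (1) follows because $\Ad(m)^{\pm1}$ has norm $O(\|m\|)$ on $\fn$ and $\fnb$.
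\end{proof}

Taking $t=0$ shows that $\Gamma$ acts properly on $\calU$. Let $Y=\Gamma\backslash\calU$, and let $\calK_\pm,\calK\subseteq Y$ be the images of $\widetilde\calK_\pm,\widetilde\calK$. We also write $E$ for the generator of $\varphi_t$ on $Y$.

\begin{prop}\label{prop:Flow}
\begin{enumerate}[(1)]
\item\label{prop:Flow1} If $v_j\to v$ and $\varphi_{t_j}v_j\to v'$ in $Y$ with $t_j\to+\infty$, then $v\in\calK_+$ and $v'\in\calK_-$.
\item The set $\calK$ is compact and hyperbolic, with stable and unstable bundles induced by $\fn$ and $\fnb$. Orbits in $\calK_\pm$ converge to $\calK$ as $t\to\pm\infty$.
\item The closed orbits, including the multiple ones, correspond bijectively to the conjugacy classes $[\gamma]\neq[e]$. The orbit of $[\gamma]$ has period $\ell(\gamma)$, and $\gamma$ is conjugate in $G$ to an element $l_\gamma\in a_{\ell(\gamma)}M$.
\end{enumerate}
\end{prop}

\begin{proof}
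Part (1) is Lemma~\ref{lem:Relations}~(2).

For (2), let $gM\in\widetilde\calK$ and choose a geodesic $(\gamma_k)_{k\in\Z}$ in the Cayley graph from $g\xi_-$ to $g\xi_+$. The pairs of endpoints of geodesics through $e$ form a compact set of pairs of distinct points. Hence $ga_{t_k}m_k=\gamma_kg_k$, with $g_k$ in a compact set over $\widetilde\calK$ which does not depend on $g$. The differences $t_{k+1}-t_k$ are uniformly bounded, and $t_k\to\pm\infty$ as $k\to\pm\infty$ by Lemma~\ref{lem:Relations}. So some $t_k$ lies in a fixed bounded interval, which proves compactness. For a relation $ga_tm=\gamma g'$, the differential of $\varphi_t$ in the frames $g$ and $g'$ is $\Ad(a_tm)^{-1}$. Hyperbolicity therefore follows from Lemma~\ref{lem:Relations}~(1). The same estimate gives the convergence, because every point of $\widetilde\calK_+$ has the form $gn'M$ with $gM\in\widetilde\calK$ and $n'\in N$, and $\iota$ exchanges $\calK_+$ and $\calK_-$.

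For (3), a closed orbit of period $\ell$ gives a relation $\gamma g=ga_\ell m$. Applying Lemma~\ref{lem:Relations} to its powers shows that $g\xi_\pm$ span the attracting and repelling fixed points of $\gamma$ and that $\ell=\ell(\gamma)$. Conversely, each $\gamma\neq e$ has two such fixed points in $\Lambda$, and the stabilizer of the lines $\xi_\pm\F$ is $MA$. So $\gamma$ translates the orbit joining these points.
\end{proof}

The map $D_\gamma$ is conjugate to $\Ad(l_\gamma)|_{\fnb}$. By Lemma~\ref{lem:Relations}, its eigenvalues have modulus at most $e^{-c\ell(\gamma)}$, and every class contains an element of norm $O(e^{\ell(\gamma)})$. Thus the product $Z_\Gamma(s)$ converges and has no zeros for $\RE s>\delta_\Gamma-\rho$. Moreover,
\begin{equation}\label{eq:PoincareMap}
|\det(1-\calP_\gamma)|=e^{2\rho\ell(\gamma)}\det(1-D_\gamma)^2,\qquad\det(1-D_\gamma)>0.
\end{equation}

\subsection{Resonant states}

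The results of \cite{DG16} are formulated on compact convex domains. The next lemma, a variant of the isolating blocks of Conley--Easton~\cite{CE71}, provides enough of them. It is proved in Appendix~\ref{app:Convex}.

\begin{lem}\label{lem:Convex}
Every compact subset of $Y$ lies in the interior $U$ of a compact domain $\overline U$ with smooth boundary and the following properties. A boundary defining function $r\geq0$ satisfies $E^2r<0$ on $\partial U$, and every orbit segment with endpoints in $\overline U$ lies in $\overline U$.
\end{lem}

Let $\widetilde Y\subseteq\Gamma\backslash G$ be the preimage of $Y$. The group $MA$ and the Lie algebra $\fg$ act on $\calD'(\widetilde Y)$ by right translation and differentiation. They preserve the subspace $\calW$ of distributions which are supported over $\calK_+$ and whose wave front set annihilates $\fm\oplus\fa\oplus\fn$. For a finite-dimensional representation $\tau$ of $MA$ let
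$$ \calV_\tau(z)=\{u\in(\calW\otimes\tau)^M:(E-z)^ku=0\text{ for some }k\}, $$
where $M$ and $E$ act on the tensor product. Its elements are distribution sections of the bundle over $Y$ associated with $\tau$. For trivial $\tau$ we write $\calV(z)\subseteq\calD'(Y)$.

\begin{thm}[{see \cite[Theorems 1, 2 and 4]{DG16}}]\label{thm:DG}
\begin{enumerate}[(1)]
\item The operator
$$ Q(z):C_c^\infty(Y)\to\calD'(Y),\qquad Q(z)f=\int_0^\infty e^{-zt}f\circ\varphi_t\,dt\qquad(\RE z>0), $$
continues meromorphically to $\C$. Its polar part at $z_0$ is $(z-E)^{-1}\Pi_{z_0}$, where $\Pi_{z_0}$ has finite rank and image $\calV(z_0)$. The kernel of $\Pi_{z_0}$ is supported in $\calK_+\times\calK_-$.
\item For every $\tau$, the series
$$ F_\tau(z)=\sum_{[\gamma]\neq[e]}\frac{\ell_0(\gamma)e^{-z\ell(\gamma)}\tr\tau(l_\gamma)}{|\det(1-\calP_\gamma)|}\qquad(\RE z\gg0) $$
continues meromorphically to $\C$ with at most simple poles. Its residue at $z_0$ is $\dim\calV_\tau(z_0)<\infty$.
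\end{enumerate}
\end{thm}

\begin{proof}
The cited theorems give these statements on each domain $U\supseteq\calK$ from Lemma~\ref{lem:Convex}, for the vector field $-E$. Indeed, by Proposition~\ref{prop:Flow} the set of points which stay in $\overline U$ for all positive times is $\calK_+\cap\overline U$. Over this set, the bundle called $E_+^*$ in \cite{DG16} consists of the covectors which annihilate $E$ and decay in positive time. It is the annihilator of $\fa\oplus\fn$, because the latter is continuous, invariant and has this description over $\calK$.

By convexity, the resolvents for different $U$ are restrictions of one another. The support of a resonant state is a flow invariant closed subset of $\calK_+$, so it meets $\calK$ unless it is empty. Restriction of resonant states to a smaller domain is therefore injective. It is bijective because by (2) the dimension does not depend on $U$. Now let $U$ exhaust $Y$.
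\end{proof}

\subsection{The Selberg zeta function}

We have $\sum_k\tr S^kD_\gamma=\det(1-D_\gamma)^{-1}$ and $\sum_j(-1)^j\tr\wedge^jD_\gamma=\det(1-D_\gamma)$. Together with \eqref{eq:PoincareMap} this gives
\begin{equation}\label{eq:LogDerivative}
\frac{Z_\Gamma'(s)}{Z_\Gamma(s)}=\sum_{[\gamma]\neq[e]}\frac{\ell_0(\gamma)e^{-s\ell(\gamma)}}{|\det(1-\calP_\gamma)|^{1/2}}=\sum_j(-1)^jF_{\wedge^j\fn^*}(s-\rho).
\end{equation}
By Theorem~\ref{thm:DG} the right-hand side has simple poles with integer residues. Hence $Z_\Gamma$ is meromorphic on $\C$, and
\begin{equation}\label{eq:Order}
\ord_sZ_\Gamma=\sum_j(-1)^j\dim\calV_{\wedge^j\fn^*}(s-\rho).
\end{equation}

\section{Meromorphic continuation}

Fix a smooth function $\psi\geq0$ with $\psi(t)=0$ for $t\leq1$ and $\psi(t)=1$ for $t\geq2$. We regard functions of $t$ which vanish for $t\leq1$ as kernels on $X\times X$, extended by zero outside $\calO$. Let $S(s)$ and $T(z)$ be the operators on $X_\Gamma$ obtained by summing the kernels
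$$ \psi(t)\Phi_s(t)\qquad\text{and}\qquad\psi(t)e^{-zt}J(t)^{-1},\qquad t=t(x,\gamma y), $$
over $\gamma\in\Gamma$. By \eqref{eq:Distance}, the sums converge locally uniformly on $\Omega\times\Omega$ for $\RE s>\delta_\Gamma-\rho$ (away from the poles of $\Phi_s$) and for $\RE z>\delta_\Gamma-2\rho$, respectively.

By Lemma~\ref{lem:Kappa}, the kernel $G_s-\kappa(s)\psi\Phi_s=(1-\psi)G_s$ is supported in $\{|[x,y]|\leq\cosh2\}$. Its sum over $\Gamma$ is therefore locally finite, and
\begin{equation}\label{eq:Splitting}
R_\Gamma(s)=\kappa(s)S(s)+R^0(s),
\end{equation}
where $R^0(s)$ is meromorphic on $\C$ and holomorphic outside $\half\Z$.

\begin{lem}\label{lem:Cutoff}
Let $C\subseteq\Omega$ be compact. The set of $v\in\pi^{-1}(C)$ which lie in $\widetilde\calK_+\cup\widetilde\calK_-$ or satisfy $\pi(\varphi_tv)\in\Gamma C$ for some $|t|\geq1$ is relatively compact in $\pi^{-1}(C)$.
\end{lem}

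\begin{proof}
Write $v=(x,\dot x)$. In the first case $x\pm\dot x=\zeta[\zeta,x]^{-1}$ with $\zeta\in\Lambda$. In the second case $x+\dot x\tanh t=\gamma y[\gamma y,x]^{-1}$ with $y\in C$ and $|[\gamma y,x]|>1$. By compactness of $\Lambda$ and \eqref{eq:Distance}, the vector $\dot x$ is bounded in both cases.
\end{proof}

Although the fibres of $\pi$ are not compact, the lemma allows us to pair a distribution $u$ supported in $\calK_+$ or $\calK_-$ with $\pi^*f$, for $f\in C_c^\infty(X_\Gamma)$. We define $\pi_*u\in\calD'(X_\Gamma)$ by $\langle\pi_*u,f\rangle=\langle u,\pi^*f\rangle$.

\begin{thm}\label{thm:MeroCont}
The families $S(s)$ and $R_\Gamma(s)$ continue meromorphically to $\C$ as operators $C_c^\infty(X_\Gamma)\to\calD'(X_\Gamma)$. At $s_0\notin-1-\N$, the polar part of $S(s)$ is that of the finite sum
\begin{equation}\label{eq:PolarSum}
\sum_{k\geq0}b_k(s)\,\pi_*(s-\rho+2k-E)^{-1}\Pi_{s_0-\rho+2k}\,\pi^*.
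\end{equation}
The poles of $R_\Gamma(s)$ outside $\half\Z$ have finite rank.
\end{thm}

\begin{proof}
Let $f_1,f_2\in C_c^\infty(X_\Gamma)$ be supported in the image of a compact set $C\subseteq\Omega$. By \eqref{eq:Jacobian},
$$ \langle T(z)f_1,f_2\rangle=\int_0^\infty\psi(t)e^{-zt}\int_Y\pi^*f_1(\varphi_tv)\,\pi^*f_2(v)\,dv\,dt. $$
Choose $h\in C_c^\infty(Y)$ equal to $1$ near the image of the closure of the set in Lemma~\ref{lem:Cutoff}. The integrand does not change if we multiply it by $h(v)h(\varphi_tv)$. So the integral differs from $\langle Q(z)(h\pi^*f_1),h\pi^*f_2\rangle$ by an integral over $0\leq t\leq2$, which is entire in $z$. Hence $T(z)$ continues meromorphically, with polar part $\pi_*(z-E)^{-1}\Pi_{z_0}\pi^*$ at $z_0$.

By \eqref{eq:Expansion} and \eqref{eq:Distance}, the difference
$$ S(s)-\sum_{k<k_0}b_k(s)T(s-\rho+2k) $$
is given by a convergent series for $\RE s>\delta_\Gamma-\rho-2k_0$. It is meromorphic there with poles in $-1-\N$. Since $k_0$ is arbitrary and $\Pi_z=0$ for $\RE z>0$, this proves the claims about $S(s)$. Those about $R_\Gamma(s)$ follow from \eqref{eq:Splitting}.
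\end{proof}

\section{Resonances and residue operators}

We now show that both \eqref{eq:Order} and \eqref{eq:PolarSum} reduce to the space $\calI(s)$.

\subsection{Infinitesimal characters}

The commutative algebra $\calZ=U(\fg_\C)^G$ acts on $\calW$ and commutes with $MA$. It therefore acts on the finite-dimensional spaces $\calV_\tau(z)$, and it commutes with $Q(z)$, $\Pi_z$ and $\iota^*$. Let $\chi_s$ be the character by which $\calZ$ acts on a vector annihilated by $\fm\oplus\fn$ and by $E-s+\rho$. For a $\calZ$-module $V$ we write $V[\chi_s]$ for the generalized eigenspace.

Extend $\fa$ by a Cartan subalgebra of $\fm_\C$, and let $\alpha$ be the linear form which vanishes on the latter and satisfies $\alpha(E)=1$. Choose positive roots for $\fm_\C$, with half sum $\rho_\fm$. Then $\chi_s$ has Harish-Chandra parameter $s\alpha+\rho_\fm$. This parameter is conjugate to its negative, by $\iota$ and the longest Weyl group element of $\fm_\C$. Hence
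\begin{equation}\label{eq:Transpose}
\chi_s(\omega^t)=\chi_s(\omega)\qquad(\omega\in\calZ).
\end{equation}

Let $\calV\subseteq\calW$ be the sum of all finite-dimensional $MA$-invariant subspaces whose $M$-action is a direct sum of subrepresentations of tensor powers of $\fg_\C$. This is a $\fg$-submodule. The group $M$ acts semisimply on it and $E$ acts locally finitely.

\begin{lem}\label{lem:Nilpotent}
Every $u\in\calV$ is annihilated by all sufficiently long products of elements of $\fn$.
\end{lem}

\begin{proof}
We may assume that $u$ lies in a subspace $V$ as above on which $E$ has a single eigenvalue $z$. Let $\tau=V^*$, with $A$ acting trivially. The inclusion $V\to\calW$ is an element of $\calV_\tau(z)$. Differentiating it $k$ times along $\fn$ gives an element of $\calV_{\tau_k}(z)$, where $\tau_k=(\fn^*)^{\otimes k}\otimes\tau$. The eigenvalues of $\tau_k(l_\gamma)$ have modulus at most $e^{(c'-ck)\ell(\gamma)}$, with $c'$ independent of $k$ and $\gamma$. For large $k$ the series $F_{\tau_k}$ thus converges near $z$, and $\calV_{\tau_k}(z)=0$ by Theorem~\ref{thm:DG}.
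\end{proof}

\begin{prop}\label{prop:Vanishing}
Let $s\notin-\half\N$ and let $k\geq1$ be an integer. Then $s-\rho+k$ is not an eigenvalue of $E$ on $\calV[\chi_s]$.
\end{prop}

\begin{proof}
Suppose that it is. Elements of $\fn$ raise eigenvalues of $E$ by $1$ or $2$. By Lemma~\ref{lem:Nilpotent}, after increasing $k$ we find an eigenvector in $\calV[\chi_s]$ which is annihilated by $\fn$. We may take it to be a highest weight vector for $\fm_\C$. Its weight $\nu$ is dominant and occurs in a tensor power of $\fg_\C$. It is then a highest weight vector for $\fg_\C$, so
\begin{equation}\label{eq:Linked}
(s+k)\alpha+\nu+\rho_\fm=w(s\alpha+\rho_\fm)
\end{equation}
for a signed permutation $w$ of the standard coordinates of $\fg_\C=\mathfrak{so}(n,\C)$, $\mathfrak{gl}(n,\C)$ or $\mathfrak{sp}(2n,\C)$. In these coordinates $\alpha$ equals $e_1$, $\half(e_1-e_n)$ or $\half(e_1+e_2)$, respectively. The vectors $\nu$ and $\rho_\fm$ are orthogonal to $\alpha$. Their coordinates lie in $\half\Z$, since $\nu$ differs from a sum of roots by an element of $\Z\alpha$, and $\rho_\fm+\rho\alpha$ is a half sum of positive roots of $\fg_\C$.

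Suppose first that $s>0$. Since $|\nu+\rho_\fm|\geq|\rho_\fm|$, taking norms in \eqref{eq:Linked} gives $s+k\leq s$, a contradiction.

In the remaining case $s\notin\half\Z$. By \eqref{eq:Linked}, the coordinates of $s(w\alpha-\alpha)$ lie in $\half\Z$. So no coordinate of $w\alpha-\alpha$ equals $\pm\half$ or $\pm1$, which forces $w\alpha=\pm\alpha$. The inner product of \eqref{eq:Linked} with $\alpha$ now gives $s+k=\pm s$, again a contradiction.
\end{proof}

\subsection{Zeros of the Selberg zeta function}

Pulling back along $G\to G/MN=\Xi$ turns the Euler operator into $E$. It identifies $\calI(s)$ with the subspace of $\calV(s-\rho)$ annihilated by $\fn$. Indeed, $\widetilde\calK_+$ is closed in $G/M$, is contained in $\calU$ and is the full preimage of $\Lambda$. The wave front condition follows from the differential equations.

\begin{prop}\label{prop:Zeros}
For $s\notin-\half\N$ we have $\calV(s-\rho)[\chi_s]=\calI(s)$ and $\ord_sZ_\Gamma=\dim\calI(s)$.
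\end{prop}

\begin{proof}
For $\omega\in\calZ$ let $\omega_0\in U(\fm_\C\oplus\fa_\C)$ be defined by $\omega-\omega_0\in U(\fg_\C)\fn$. On $M$-invariant vectors $\omega_0$ acts as a polynomial in $E$ with value $\chi_s(\omega)$ at $s-\rho$. This gives $\calI(s)\subseteq\calV(s-\rho)[\chi_s]$. Conversely, $\fn$ annihilates $\calV(s-\rho)[\chi_s]$ by Proposition~\ref{prop:Vanishing}.

Consider the complex $\calV\otimes\wedge^\bullet\fn^*$ which computes $H^\bullet(\fn,\calV)$. Its $M$-invariant part with generalized $E$-eigenvalue $s-\rho$ is a direct summand, namely the finite-dimensional complex
$$ C^j=\calV_{\wedge^j\fn^*}(s-\rho). $$
By \eqref{eq:Order}, its Euler characteristic is $\ord_sZ_\Gamma$. The Casselman--Osborne Theorem (see \cite{CO75} and \cite[Theorem 7.56]{KV95}) states that, for any $\fg$-module, the action of $\omega$ on the $\fn$-cohomology through the coefficients equals the natural action of $\omega_0$. Hence $H^j(C^\bullet)=H^j(C^\bullet)[\chi_s]$, and
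$$ \ord_sZ_\Gamma=\sum_j(-1)^j\dim C^j[\chi_s]. $$
For $j\geq1$ the eigenvalues of $E$ on $\wedge^j\fn^*$ are negative integers. In an eigenbasis, the components of an element of $C^j[\chi_s]$ are thus generalized eigenvectors of $E$ in $\calV[\chi_s]$ with eigenvalues $s-\rho+k$, $k\geq1$. They vanish by Proposition~\ref{prop:Vanishing}. Only $C^0[\chi_s]=\calI(s)$ remains.
\end{proof}

\subsection{The Poisson transform}

Every invariant differential operator on $X$ is a polynomial in $\Box$ (see \cite{Far79}). So for $\omega\in\calZ$ there is a polynomial $p_\omega$ with $\omega\pi^*=\pi^*p_\omega(\Box)$. The right action of $\omega$ on functions on $G$ equals the left action of $\omega^t$. Under the left action, $P(\cdot,\xi_+)^{s-\rho}$ is $MN$-invariant and has $E$-eigenvalue $s-\rho$. Using \eqref{eq:Transpose} and then transposing, we find
\begin{equation}\label{eq:Intertwining}
p_\omega(\rho^2-s^2)=\chi_s(\omega)\qquad\text{and}\qquad\pi_*\omega=p_\omega(\Box)\pi_*.
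\end{equation}
For the Casimir element this gives
\begin{equation}\label{eq:Casimir}
\Box\pi_*u=\pi_*\big(\rho^2-(E+\rho)^2\big)u\qquad(u\in\calI(s)).
\end{equation}

The map $gM\mapsto(gx_0,g\xi_+\F)$ identifies $G/M$ with $\{(x,b)\in X\times B:P(x,b)\neq0\}$. In these coordinates $g\xi_+=b/P(x,b)$ in $\Xi$, and $dv$ is a multiple of $P(x,b)^{-2\rho}dx\,db$. We normalize $db$ so that the factor is $1$. An element of $\calI(s)$ is a finite sum $u(rb)=\sum_jr^{s-\rho}(\log r)^ju_j(b)$ with $\supp u_j\subseteq\Lambda$. Hence
\begin{equation}\label{eq:Poisson}
\pi_*u(x)=\sum_j\int_BP(x,b)^{-s-\rho}\big(-\log P(x,b)\big)^ju_j(b)\,db\qquad(x\in\Omega).
\end{equation}
We call this the \emph{Poisson transform} of $u$. It is real analytic because $P>0$ on $\Omega\times\Lambda$.

\begin{prop}\label{prop:Injective}
For $s\notin-\half\N$ the Poisson transform is injective on $\calI(s)$.
\end{prop}

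\begin{proof}
By \eqref{eq:Casimir} the kernel is invariant under $(E+\rho)^2$. Since $s\neq0$, the operator $E+\rho+s$ is invertible on $\calI(s)$. A non-zero kernel therefore contains a homogeneous element $u\neq0$.

After a translation we may assume $x_0\in\Omega$. Then $\Lambda$ lies in the chart of isotropic vectors $(1,b')$, $b'\in\F^{n-1}$. Put $\lambda=s+\rho$. By \eqref{eq:Poisson}, $u$ defines a non-zero compactly supported distribution on $\F^{n-1}$ which annihilates the functions
$$ b'\mapsto|1+[x',b']|^{-\lambda} $$
for all small $x'\in\F^{n-1}$. We show that their Taylor coefficients at $x'=0$ span all polynomials in $b'$, which is a contradiction.

For $\F=\R$ the expansion is $\sum_k\binom{-\lambda}{k}[x',b']^k$. For $\F=\C$ it is
$$ \sum_{j,k}\binom{-\lambda/2}{j}\binom{-\lambda/2}{k}[x',b']^j\,\overline{[x',b']}^{\,k}. $$
In both cases the claim holds if $\lambda\notin-\N$.

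For $\F=\H$ we use $\H\otimes_\R\C\simeq M_2(\C)$. The function becomes $\det(1-\mathbf{b}\mathbf{x})^{-\lambda/2}$, where the entries of the $2\times(2n-2)$ matrix $\mathbf{b}$ and of the $(2n-2)\times2$ matrix $\mathbf{x}$ are linear coordinates for $b'$ and $x'$. The Cauchy identity and the hook content formula (see \cite[Chapter I]{Mac95}) give
$$ \det(1-\mathbf{b}\mathbf{x})^{-\lambda/2}=\sum_\mu\ \prod_{(i,j)\in\mu}\frac{\lambda/2+j-i}{h(i,j)}\ \tr\big(S_\mu(\mathbf{b})S_\mu(\mathbf{x})\big). $$
Here $\mu$ runs over the partitions with at most two rows, $h(i,j)$ is the hook length and $S_\mu$ is the Schur functor. The matrix entries of all $S_\mu(\mathbf{b})$ form a basis of the polynomials in $\mathbf{b}$, and likewise for $\mathbf{x}$. So the claim holds if $\lambda\notin2-2\N$.

All excluded values of $\lambda$ satisfy $\lambda-\rho\in-\half\N$.
\end{proof}

\subsection{The residue operators}

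\begin{prop}\label{prop:PolarPart}
Let $s_0\notin-\half\N$. There are bases $(u_i)$ and $(u_i')$ of $\calI(s_0)$ such that the polar part of $S(s)$ at $s_0$ has the kernel
$$ \sum_i\pi_*\big((s-\rho-E)^{-1}u_i\big)(x)\ \pi_*u_i'(y). $$
\end{prop}

\begin{proof}
The operator $(\Box-\rho^2+s^2)S(s)$ is the sum over $\Gamma$ of a kernel supported in $1\leq t\leq2$, so it is holomorphic near $s_0$. Comparing Laurent coefficients shows that the coefficients of the polar part of $S(s)$ take values in the generalized eigenspace of $\Box$ for the eigenvalue $\rho^2-s_0^2$. Let $\omega\in\calZ$ act on $\calD'(X_\Gamma)$ by $p_\omega(\Box)$. By \eqref{eq:Intertwining}, these values lie in $\calD'(X_\Gamma)[\chi_{s_0}]$, and $\pi_*$ is $\calZ$-linear.

Let $\mathrm{pr}$ be the projection of the finite-dimensional $\calZ$-module $\bigoplus_{k\geq0}\calV(s_0-\rho+2k)$ onto its generalized $\chi_{s_0}$-eigenspace. It commutes with $E$. By the previous paragraph, we can insert $\mathrm{pr}$ after $\pi_*$ in \eqref{eq:PolarSum} without changing the polar part. By Proposition~\ref{prop:Vanishing} this removes all terms with $k\geq1$. Writing $\Pi=\Pi_{s_0-\rho}$, the polar part is therefore
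$$ \pi_*(s-\rho-E)^{-1}\,\mathrm{pr}\,\Pi\,\pi^*. $$

By Proposition~\ref{prop:Zeros}, the image of $\mathrm{pr}\,\Pi$ is $\calI(s_0)$. Since $\iota$ reverses the flow and preserves $dv$, we have $Q(z)^t=\iota^*Q(z)\iota^*$ and hence $\Pi^t=\iota^*\Pi\iota^*$. So the kernel of $\mathrm{pr}\,\Pi$ has the form $\sum_iu_i\otimes\iota^*u_i'$, with $(u_i)$ a basis of $\calI(s_0)$ and linearly independent $u_i'\in\calV(s_0-\rho)$. For $\omega\in\calZ$ and large $j$,
$$ \mathrm{pr}\,\Pi\,(\omega-\chi_{s_0}(\omega))^j=(\omega-\chi_{s_0}(\omega))^j\,\mathrm{pr}\,\Pi=0. $$
Transposing and using \eqref{eq:Transpose} gives $u_i'\in\calV(s_0-\rho)[\chi_{s_0}]=\calI(s_0)$. Thus $(u_i')$ is also a basis of $\calI(s_0)$, and the claim follows from $\pi\circ\iota=\pi$.
\end{proof}

\begin{thm}\label{thm:Main}
Let $s_0\notin\half\Z$. The Poisson transform is an isomorphism from $\calI(s_0)$ onto the image of the residue of $R_\Gamma(s)$ at $s_0$, and
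$$ m(s_0)=\dim\calI(s_0)=\ord_{s_0}Z_\Gamma. $$
The homogeneous elements of $\calI(s_0)$ correspond to the eigenfunctions of $\Box$ in this image. The order of the pole is the size of the largest Jordan block of $E$ on $\calI(s_0)$.
\end{thm}

\begin{proof}
By \eqref{eq:Splitting} and Proposition~\ref{prop:PolarPart}, the residue has the kernel
$$ \sum_i\pi_*\big(\kappa(E+\rho)u_i\big)\otimes\pi_*u_i'. $$
By Lemma~\ref{lem:Kappa}, $\kappa$ is holomorphic and non-zero at $s_0$, so $\kappa(E+\rho)$ is an automorphism of $\calI(s_0)$. By Proposition~\ref{prop:Injective}, both families of functions in this kernel are bases of $\pi_*\calI(s_0)$. This determines the image and the rank, and Proposition~\ref{prop:Zeros} identifies the rank with $\ord_{s_0}Z_\Gamma$. The statement on eigenfunctions follows from \eqref{eq:Casimir}, since $E+\rho+s_0$ is invertible. Finally, the coefficient of $(s-s_0)^{-j-1}$ is obtained by replacing $u_i$ with $(E+\rho-s_0)^ju_i$.
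\end{proof}

\begin{rmrk}\label{rem:DGM}
The proof uses $R_\Gamma(s)$ only through \eqref{eq:Splitting}. In \cite{DGM25}, where $\F=\R$ and $p=q=2$, the kernel $G_s$ is replaced by a Feynman kernel. It is entire in $s$, and on $\calO$ it is a constant multiple of $\Phi_s(t)=e^{-st}/(2\sinh t)$. (The spectral parameter there is $s-1$.) For that resolvent, Theorem~\ref{thm:Main} therefore holds at every $s_0\notin-\half\N$. At these points Proposition~\ref{prop:Injective} also settles the question in \cite{DGM25} on the non-vanishing of the push-forward on $\Omega$.
\end{rmrk}

\section{The trace formula}

To pass from Theorem~\ref{thm:Main} to a trace formula we need a growth estimate. It is proved in Appendix~\ref{app:Growth} by the method of Ruelle~\cite{Rue76} and Fried~\cite{Fri86}.

\begin{lem}\label{lem:Growth}
The function $Z_\Gamma$ is a quotient of two entire functions which are bounded by $\exp\big(C(1+|s|)^{\dim X}\big)$ for some $C>0$.
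\end{lem}

\begin{thm}\label{thm:Trace}
The number of resonances with $|s|\leq r$, counted with multiplicity, is $O(r^{\dim X})$. The function $\Theta(t)=\sum_{s\in\frac12\Z}(\ord_sZ_\Gamma)e^{st}$ is real analytic on $(0,\infty)$, and in $\calD'(0,\infty)$
\begin{equation}\label{eq:Trace}
\sum_{s\notin\frac12\Z}m(s)e^{st}+\Theta(t)=\sum_{[\gamma]\neq[e]}\frac{\ell_0(\gamma)}{|\det(1-\calP_\gamma)|^{1/2}}\,\delta(t-\ell(\gamma)).
\end{equation}
There are infinitely many non-real resonances. Together with their multiplicities they determine the right-hand side of \eqref{eq:Trace}.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:Growth} and Jensen's formula, $\sum_{|\sigma|\leq r}|\ord_\sigma Z_\Gamma|=O(r^{\dim X})$. With Theorem~\ref{thm:Main} this gives the first claim. All zeros and poles satisfy $\RE\sigma\leq\delta_\Gamma-\rho$. So $\sum_\sigma(\ord_\sigma Z_\Gamma)e^{\sigma t}$ converges in $\calD'(0,\infty)$, and any partial sum over real $\sigma$ is holomorphic for $\RE t>0$.

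For an integer $k>\dim X$, Hadamard's factorization gives
$$ \Big(-\frac{d}{ds}\Big)^k\frac{Z_\Gamma'(s)}{Z_\Gamma(s)}=k!\sum_\sigma\frac{\ord_\sigma Z_\Gamma}{(s-\sigma)^{k+1}}. $$
Let $\phi\in C_c^\infty(0,\infty)$. Multiply by $\frac{1}{2\pi i}\int t^{-k}\phi(t)e^{st}\,dt$ and integrate over a vertical line to the right of $\delta_\Gamma-\rho$. Both sides can be integrated termwise, because the multiplier decays rapidly on this line. By \eqref{eq:LogDerivative} and Laplace inversion we obtain
$$ \sum_{[\gamma]\neq[e]}\frac{\ell_0(\gamma)\phi(\ell(\gamma))}{|\det(1-\calP_\gamma)|^{1/2}}=\sum_\sigma\ord_\sigma Z_\Gamma\int_0^\infty\phi(t)e^{\sigma t}\,dt. $$
By Theorem~\ref{thm:Main} this is \eqref{eq:Trace}.

The right-hand side of \eqref{eq:Trace} is a non-zero measure with discrete support. It differs from the sum over the non-real resonances by a smooth function. This implies the last two claims.
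\end{proof}

\begin{rmrk}\label{rem:Fuchsian}
Let $q\geq2$, and let $\Gamma\subseteq\mathrm{SO}_0(1,q)\subseteq\upO(p,q)$ be the fundamental group of a closed hyperbolic manifold $\Sigma$ with Laplace eigenvalues $(\frac{q-1}{2})^2+r_j^2$. Compared with $\mathrm{SO}_0(1,q)$, the map $D_\gamma$ has $p-1$ additional eigenvalues $e^{-\ell(\gamma)}$. So $Z_\Gamma(s)=\prod_{k\in\N^{p-1}}Z_\Sigma(s+\frac{p-1}{2}+|k|)$, where the Selberg zeta function $Z_\Sigma$ of $\Sigma$ has its non-real zeros at $\pm ir_j$, $r_j>0$. The non-real resonances of $X_\Gamma$ are therefore
$$ s=-\tfrac{p-1}{2}-|k|\pm ir_j\qquad(k\in\N^{p-1},\ r_j>0). $$
By Weyl's law, their number in $\{|s|\leq r\}$ is of order $r^{p+q-1}=r^{\dim X}$.
\end{rmrk}

\appendix

\section{Proof of Lemma~\ref{lem:Kappa}}\label{app:Kappa}

\begin{enumerate}[(1)]
\item On $\calO$, the invariant kernel $G_s$ depends only on $t$ and solves the radial equation. So $G_s=\kappa(s)\Phi_s+\kappa^-(s)\Phi_{-s}$ with meromorphic coefficients. Let $\RE s>\rho$, $s\notin\R$, and let $f\geq0$ be a non-zero test function supported near $x_0$. As $T\to\infty$, the difference $t(x,a_Ty)-T$ converges uniformly for $x,y\in\supp f$, and the limit is small if the support is. If $\kappa^-(s)\neq0$, then $|\langle R(s)(f\circ a_{-T}),f\rangle|$ therefore grows like $e^{(\RE s-\rho)T}$. This contradicts the boundedness of $R(s)$ on $L^2(X)$. Hence $\kappa^-=0$.

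\item Regard $\F^n$ as $\R^{dp,dq}$, and let $X'$ be the corresponding real hyperbolic space. It has the same $\rho$ as $X$. We lift its resolvent kernel $G_s'(\cdot,x_0)$ to the hyperboloid. Away from $\pm x_0$, the function $u=\RE[\cdot,x_0]$ is a submersion onto $\R$ whose fibres are the orbits of $\upO(dp-1,dq)$. So there $G_s'=g_s(u)$ for an even distribution $g_s$ on $\R$. By (1), $g_s$ is smooth for $|u|>1$, and $g_s(u)=|2u|^{-\lambda}(\kappa'(s)+o(1))$ as $|u|\to\infty$. Here $\lambda=s+\rho$, and $\kappa'$ is the coefficient belonging to $X'$.

For $r>1$ let $M_k(r)$ be the mean of $g_s(rv_1)$ over $v\in S^{k-1}$. A compactly supported part of $g_s$ contributes $O(r^{-1})$ to this mean. For generic $s$ with $\RE\lambda<1$, dominated convergence thus gives
\begin{equation}\label{eq:Means}
\lim_{r\to\infty}(2r)^\lambda M_k(r)=\kappa'(s)\int_{S^{k-1}}|v_1|^{-\lambda}\,dv=\kappa'(s)\,\frac{\Gamma(\frac k2)\Gamma(\frac{1-\lambda}{2})}{\sqrt\pi\,\Gamma(\frac{k-\lambda}{2})}.
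\end{equation}

\item Functions on $X$ are the $\U(1;\F)$-invariant functions on $X'$, and the two Laplacians agree on them. So $G_s$ is a constant multiple of the $\U(1;\F)$-average of $G_s'$, which on $\calO$ is $M_d(\cosh t)$. Hence $\kappa(s)$ is a constant multiple of \eqref{eq:Means} for $k=d$.

On the other hand, $M_{dp}(\cosh T)$ is the average of $G_s'(\cdot,x_0)$ over the orbit of $a_Tx_0$ under $\upO(dp)\times\upO(dq)$. On functions invariant under this group, $\Box$ is the Jacobi operator with weight $(\cosh T)^{dp-1}(\sinh T)^{dq-1}$. For $\RE s>0$ its regular solution is asymptotic to $c_0(s)e^{(s-\rho)T}$, where (see \cite{Koo84})
$$ c_0(s)=\frac{2^{\rho-s}\Gamma(\frac{dq}{2})\Gamma(s)}{\Gamma(\frac{s+\rho}{2})\Gamma(\frac{s+dq-\rho}{2})}. $$
The Wronskian with the solution $\theta_s(T)\sim e^{-\lambda T}$ is a constant multiple of $sc_0(s)$. The Sturm--Liouville formula for the Green function gives $M_{dp}(\cosh T)=\const\times\theta_s(T)/(sc_0(s))$, first for $\RE s>0$ and then for all $s$ by continuation. So \eqref{eq:Means} for $k=dp$ equals $\const/(sc_0(s))$. Eliminating $\kappa'(s)$ yields
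$$ \kappa(s)=\const\times\frac{\Gamma(\frac{dp-\lambda}{2})}{\Gamma(\frac{d-\lambda}{2})\,s\,c_0(s)}, $$
which is the claimed formula.\qed
\end{enumerate}

\section{Proof of Lemma~\ref{lem:Convex}}\label{app:Convex}

We may assume that the given compact set $C$ is a neighborhood of $\calK$.
\begin{enumerate}[(1)]
\item We first show that the union $\widehat C$ of all orbit segments with endpoints in $C$ is relatively compact. Otherwise there are segments with endpoints in $\partial C$ which leave every compact set, and their lengths tend to infinity. We may choose them to avoid the interior of $C$. By Proposition~\ref{prop:Flow}~\eqref{prop:Flow1}, their initial points accumulate at a point of $\calK_+$. The forward orbit of this point avoids the interior of $C$, but it converges to $\calK$. This is a contradiction.

\item Let $W$ be a relatively compact open set containing the closure of $\widehat C$, and let $v\in\partial W$. One of the two half orbits of $v$ avoids $C$. By symmetry we assume that it is the forward one, so that $v\notin\calK_+$. Let $V$ be a compact neighborhood of $v$ disjoint from $\calK_+$. By Proposition~\ref{prop:Flow}~\eqref{prop:Flow1}, $\varphi_t(V)$ leaves every compact set as $t\to+\infty$. After shrinking $V$, there is $\varepsilon>0$ with $\varphi_t(V)\cap C=\emptyset$ for all $t\geq-\varepsilon$.

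Choose a smooth $h\geq0$ supported in $V$ with $h(v)>0$. Choose a smooth function $\beta$ on $\R$ with $\beta=0$ on $[\varepsilon,\infty)$ and $\beta''>0$ on $(-\infty,\varepsilon)$. Put
$$ F_v=\int_\R\beta(t)\,h\circ\varphi_t\,dt. $$
On each compact set the integral extends over a bounded interval, so $F_v$ is smooth. It is non-negative, vanishes on $C$ and is positive at $v$. Moreover, $E^2F_v=\int\beta''(t)\,h\circ\varphi_t\,dt$ is non-negative, and it is positive wherever $F_v$ is.

\item A finite sum $F$ of such functions is positive on $\partial W$. Let $a$ be a regular value with $0<a<\min_{\partial W}F$, and put $\overline U=W\cap\{F\leq a\}$. This is a compact domain containing $C$ in its interior, and $r=a-F$ satisfies $E^2r<0$ on the boundary. Since $F$ is convex along orbits, $F\leq a$ on every segment with endpoints in $\overline U$. Such a segment cannot meet $\partial W$, so it lies in $\overline U$.\qed
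\end{enumerate}

\section{Proof of Lemma~\ref{lem:Growth}}\label{app:Growth}

\begin{enumerate}[(1)]
\item The hyperbolic set $\calK$ is locally maximal by Proposition~\ref{prop:Flow}. It is transitive because $\Gamma$ acts topologically transitively on pairs of distinct points of $\Lambda$ (see also \cite{DMS25b}). We use the coding theorem of Bowen~\cite[Section 5]{Bow73}, which is based on a lemma of Manning~\cite{Man71}. It provides finitely many suspension flows over two-sided subshifts of finite type $\Sigma_i$, continuous time-preserving semiconjugacies from them to $\calK$, and signs $\epsilon_i$, with the following property. Whenever $\varphi_Tv=v$ with $T>0$, the number of $T$-periodic preimages of $v$, counted with the signs $\epsilon_i$, equals $1$.

Let $\mathsf{S}$ denote the shift. A point $\mathsf{x}\in\Sigma_i$ with $\mathsf{S}^k\mathsf{x}=\mathsf{x}$ gives a closed orbit in $\calK$, and hence a conjugacy class $[\gamma_{\mathsf{x},k}]$. The above property implies $Z_\Gamma=\prod_iZ_i^{\epsilon_i}$, where
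$$ Z_i(s)=\exp\Big(-\sum_{k\geq1}\frac1k\sum_{\mathsf{S}^k\mathsf{x}=\mathsf{x}}\frac{e^{-(s+\rho)\ell(\gamma_{\mathsf{x},k})}}{\det(1-D_{\gamma_{\mathsf{x},k}})}\Big). $$
It suffices to estimate one factor $Z_i$.

\item Since $\Sigma_i$ is compact and totally disconnected, the map $\Sigma_i\to\calK$ has a continuous lift $g:\Sigma_i\to G$. With the roof function $r$, we have $g(\mathsf{x})a_{r(\mathsf{x})}M=\gamma(\mathsf{x})g(\mathsf{S}\mathsf{x})M$ for a locally constant map $\gamma:\Sigma_i\to\Gamma$. Let $b(\mathsf{x})\in\Lambda$ be the line through $g(\mathsf{x})\xi_+$. Then $\gamma(\mathsf{x})b(\mathsf{S}\mathsf{x})=b(\mathsf{x})$.

By Lemma~\ref{lem:Relations}, the differential of $\gamma(\mathsf{x})\cdots\gamma(\mathsf{S}^{k-1}\mathsf{x})$ at $b(\mathsf{S}^k\mathsf{x})$ decays exponentially in $k$, uniformly in $\mathsf{x}$. Averaging a Riemannian metric along orbits gives inner products on $T_{b(\mathsf{x})}B$, continuous in $\mathsf{x}$, for which the differential of each $\gamma(\mathsf{x})$ at $b(\mathsf{S}\mathsf{x})$ has norm at most some $\theta<1$.

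Fix a small $\varepsilon>0$, and then recode $\Sigma_i$ by long blocks. We can achieve that on the cylinder of each symbol $j$ the map $\gamma$ is a constant $\gamma_j$, the inner product is almost constant, and $b$ varies by much less than $\varepsilon$. Let $B_j$ be the complex ball of radius $\varepsilon$ for this inner product around one of the points $b(\mathsf{x})$, in the normal coordinates of a fixed real analytic metric on $B$. For each allowed transition $j\to j'$, the map $\gamma_j$ extends holomorphically and sends $\overline{B_{j'}}$ into $B_j$. The real analytic function $\ell_j(b)=\log(\|\gamma_jb\|/\|b\|)$ also extends to a neighborhood of $\overline{B_{j'}}$.

\item On the direct sum of the Bergman spaces of the balls define
$$ (\mathcal{L}_sf)_{j'}(b)=\sum_{j\to j'}e^{-(s+\rho)\ell_j(b)}f_j(\gamma_jb). $$
This operator factors through the restriction to concentric balls of smaller radius. Expanding in monomials shows that its $k$-th singular value is at most $\exp\big(C(1+|s|)-c'k^{1/\dim B}\big)$, with $C,c'>0$. Hence $\det(1-\mathcal{L}_s)$ is entire, and by Weyl's inequality it is bounded by $\exp\big(C'(1+|s|)^{\dim B+1}\big)$ (compare \cite{GLZ04}).

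If a holomorphic map $\phi$ sends a closed ball into its interior, then it has a unique fixed point $b$, and the operator $f\mapsto w\cdot(f\circ\phi)$ has trace $w(b)/\det(1-d\phi(b))$ (see \cite{Rue76,Fri86}). For the closed path given by $\mathsf{S}^k\mathsf{x}=\mathsf{x}$, the map is $\gamma_{\mathsf{x},k}=\gamma(\mathsf{x})\cdots\gamma(\mathsf{S}^{k-1}\mathsf{x})$ and its fixed point is $b(\mathsf{x})$. The weight at this point is $e^{-(s+\rho)\ell(\gamma_{\mathsf{x},k})}$. Therefore $Z_i(s)=\det(1-\mathcal{L}_s)$. Since $\dim B+1=\dim X$, the lemma follows.\qed
\end{enumerate}

\end{document}
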